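\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{The Isoperimetric Problem on $\SO(4n)$ near Half Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isoperimetric problem on the special orthogonal group $\SO(N)$, with its
bi-invariant metric, at and near half volume, for all sufficiently large $N$ divisible by
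four. The minimisers are exactly the sets on which one matrix coefficient
$\langle x,Uy\rangle$ exceeds a constant. In particular the Cheeger constant of the group
equals that of the sphere $S^{N-1}$. The proof slices the group by two-spheres whose
tangent vectors are complex structures. It combines a sharp moment inequality for a random
complex structure, obtained from a loop equation, with a remainder term in Crofton's
inequality on $S^2$ and a character bound that is uniform over all irreducible
representations.
\end{abstract}

\subjclass[2020]{49Q20, 53C42, 53C65, 60B20, 22E46}
\maketitle

\section{Introduction}\label{Intro}

The isoperimetric problem on a compact Riemannian manifold asks for the sets of least
perimeter among those of a given volume. On the classical groups it lies behind the
concentration of Haar measure \cite{GM}. Give $\SO(N)$ the bi-invariant metric defined by
\begin{equation}\label{metric}
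  \langle X,Y\rangle=\tfrac12\tr X^TY,\qquad X,Y\in\so(N).
\end{equation}
Let $\mu$ be the Haar probability measure, and let $\Per(\Omega)$ be the perimeter of
$\Omega$ divided by the volume of the group.

The simplest competitors depend on a single column. For a unit vector $y$ the map
$U\mapsto Uy$ is a Riemannian submersion onto the unit sphere $S^{N-1}$. The preimages of
spherical caps,
\begin{equation}\label{cap}
  C(x,y,t)=\{U\in\SO(N):\langle x,Uy\rangle>t\},\qquad |x|=|y|=1,
\end{equation}
will also be called \emph{caps}. For $t=0$ they have measure $\frac12$ and perimeter
\begin{equation}\label{pN}
  p_N=\frac{|S^{N-2}|}{|S^{N-1}|}=\frac{\Gamma(N/2)}{\sqrt\pi\,\Gamma((N-1)/2)}
  \sim\sqrt{\frac{N}{2\pi}} .
\end{equation}

Curvature comparison cannot show that caps are optimal. The Ricci curvature is $(N-2)/2$,
and the resulting lower bound $\sqrt{(N-2)/4\pi}$ at half volume \cite{BL} is
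asymptotically smaller than $p_N$ by a factor $\sqrt2$. Cacciatori, Shioya, Ursino and
Yokota \cite{CSUY} recently showed that $\SO(N)$, with distances multiplied by $\sqrt N$,
converges as a pyramid to infinite-dimensional Gaussian space. This identifies the correct
leading constant for concentration. It does not single out a minimiser, because the
half-spaces $\{\tr AU>0\}$ are indistinguishable in the limit, whatever the rank of $A$.
To our knowledge the only compact simple Lie groups on which the half-volume problem has
been solved are $\mathrm{SU}(2)=S^3$ and $\SO(3)=\R P^3$ \cite{RR}.

We prove two theorems. Both are exact at finite $N$, and sets are identified when they
differ by a null set.

\begin{theorem}\label{Main}
There is $N_0$ with the following property. If $N\ge N_0$ is divisible by $4$, then every
measurable $\Omega\subset\SO(N)$ satisfies
\begin{equation}\label{main}
  \Per(\Omega)\ge 4p_N\,\mu(\Omega)\bigl(1-\mu(\Omega)\bigr).
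\end{equation}
When $\mu(\Omega)=\frac12$, equality holds if and only if $\Omega$ is a cap $C(x,y,0)$.
In particular the Cheeger constant is
\[
  \inf_{0<\mu(\Omega)\le1/2}\frac{\Per(\Omega)}{\mu(\Omega)}
  =\frac{2\,\Gamma(N/2)}{\sqrt\pi\,\Gamma((N-1)/2)} .
\]
\end{theorem}

\begin{theorem}\label{Near}
For each $N$ as in Theorem \ref{Main} there is $\epsilon_N>0$ such that, for
$|v-\frac12|<\epsilon_N$, the isoperimetric regions of measure $v$ in $\SO(N)$ are exactly
the caps of measure $v$.
\end{theorem}

Some restriction on the volume is necessary, since small geodesic balls do better than
small caps. The restrictions on $N$ come from the method. We use a quaternionic structure
on $\R^N$, and a compactness argument leaves $N_0$ inexplicit. We expect Theorem
\ref{Main} to hold for all $N\ge3$, but we do not prove this.

If $J$ is an orthogonal complex structure then $t\mapsto Ue^{tJ}$ is a closed geodesic,
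and $C(x,y,0)$ cuts almost every such circle into two halves. Counting intersections with
these circles bounds the perimeter from below. Two things are needed to make the bound
sharp. First, the count favours some normal directions over others, and we must show that
it favours most those of rank two, which are the normals to caps. This is an effect of
relative order $1/N$, and we extract it from a loop equation. Second, the count loses a
term when $-\Omega$ is not the complement of $\Omega$. We recover this term by grouping
the circles into two-spheres.

The paper is arranged as follows. The slices are defined in \S\ref{Defn}. The loop equation
is derived in \S\ref{Loop} and applied at large $N$ in \S\ref{LargeN}. The inequality on
$S^2$ is proved in \S\ref{Sphere} and the character bound in \S\ref{Char}. The two theorems
follow in \S\ref{Proofs}. In \S\ref{Survey} we describe the earlier work on which the
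methods draw.

\section{Definitions for complex structures and spherical slices}\label{Defn}

We identify the tangent vector $UX$ at $U$ with $X\in\so(N)$. The matrices
$E_{ab}=e_a\wedge e_b=e_ae_b^T-e_be_a^T$, $a<b$, are orthonormal for \eqref{metric}.
Perimeter is meant in the sense of De Giorgi \cite{AFP}. For a set $\Omega$ of finite
perimeter, $\nu\in\so(N)$ is the inner unit normal and $dP$ is the perimeter measure, of
total mass $\Per(\Omega)$.

Let $N$ be even. The set
\[
  \mathcal J=\{J\in\so(N):J^2=-I\}\subset\SO(N)
\]
is one conjugacy class of $\mathrm O(N)$, and $J$ will denote a uniformly distributed
element of it. By invariance $Je_1$ is uniform on the unit sphere of $e_1^\perp$, and
\begin{equation}\label{columns}
  Je_1=-J_{12}\,e_2+\sqrt{1-J_{12}^2}\;y,\qquad Je_2=J_{12}\,e_1+\sqrt{1-J_{12}^2}\;y',
\end{equation}
where $(y,y')$ is a uniform orthonormal pair in $\{e_1,e_2\}^\perp$, independent of
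$J_{12}$. Define an $\mathrm O(N)$-invariant norm on $\so(N)$ by
$\Phi(A)=\E|\langle A,J\rangle|$. As $J_{12}$ is a coordinate on $S^{N-2}$,
\begin{equation}\label{PhiE}
  \Phi(E_{12})=\frac{\Gamma((N-1)/2)}{\sqrt\pi\,\Gamma(N/2)}=\frac1{\pi p_N}.
\end{equation}

Now let $N=4n$ and identify $\R^N$ with $\mathbb H^n$. Left multiplication by unit
quaternions gives a subgroup $H\cong\Sp(1)$ of $\SO(N)$, in which the unit imaginary
quaternions are complex structures. Let $S^2\subset H$ be the unit sphere in the span of
$1,\mathbf i,\mathbf j$, with uniform probability measure $\sigma$. A \emph{random slice}
is the map
\[
  \iota:S^2\to\SO(N),\qquad \iota(q)=UOqO^{-1},
\]
where $U\in\SO(N)$ and $O\in\mathrm O(N)$ are independent and Haar distributed. For
$g:S^2\to\{\pm1\}$, let $\ell(g)$ be the length of the boundary of $\{g=1\}$, in the sense
of perimeter, divided by $2\pi$. A hemisphere has $\ell=1$.

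\begin{lemma}\label{Slice}
Let $\Omega$ have finite perimeter and put $f=2\cdot1_\Omega-1$. Then
\[
  \E\,\ell(f\circ\iota)\le\pi\int\Phi(\nu)\,dP .
\]
\end{lemma}

\begin{proof}
Fix $q\in S^2$ and a unit tangent vector $\dot q$. Then $q^{-1}\dot q$ is a unit imaginary
quaternion. Hence $\iota(q)$ is Haar distributed, and the image $Oq^{-1}\dot qO^{-1}$ of
$\dot q$ is an independent uniform element of $\mathcal J$. The length of a vector in the
plane is $\pi/2$ times the mean absolute value of its components. So for smooth $u$
\[
  \E\int_{S^2}|\nabla(u\circ\iota)|\,d\sigma=\frac\pi2\int\Phi(\nabla u)\,d\mu .
\]
Take smooth $u_k\to1_\Omega$ in $L^1$ with $\int|\nabla u_k|\,d\mu\to\Per(\Omega)$. By
Reshetnyak's continuity theorem \cite[Thm.~2.39]{AFP},
$\int\Phi(\nabla u_k)\,d\mu\to\int\Phi(\nu)\,dP$. Along a subsequence
$u_k\circ\iota\to1_\Omega\circ\iota$ in $L^1(\sigma)$ almost surely. The total variation of
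the limit with respect to $\sigma$ is $\frac12\ell(f\circ\iota)$. Lower semicontinuity and
Fatou's lemma complete the proof.
\end{proof}

\section{Loop equation for a random complex structure}\label{Loop}

In this section and the next $N$ is any large even integer. For $A\in\so(N)$ put
\[
  \xi_A=\sqrt{N-2}\,\langle A,J\rangle .
\]
The tangent space of $\mathcal J$ at $J$ consists of the elements of $\so(N)$ that
anticommute with $J$, and the projection of $A$ onto it is $\frac12(A+JAJ)$. Let
$\partial_A$ be differentiation along the vector field $(A+JAJ)/\sqrt{N-2}$. Then
\begin{equation}\label{Kdef}
  K(A,B):=\partial_A\xi_B=\langle A,B\rangle+\langle JAJ,B\rangle .
\end{equation}
Multiplying out gives
\begin{equation}\label{Kvalues}
  K(E_{12},E_{12})=1-J_{12}^2,\qquad K(E_{12},E_{34})=J_{14}J_{23}-J_{13}J_{24}.
\end{equation}

\begin{proposition}\label{LoopEqn}
For every smooth function $\psi$ on $\mathcal J$,
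\begin{equation}\label{LE}
  \E[\xi_A\psi]=\E[\partial_A\psi].
\end{equation}
\end{proposition}

\begin{proof}
Apply the Laplacian of $\mathcal J$ to the entries of $J$. The resulting antisymmetric
matrix is fixed by the stabiliser $\mathrm U(N/2)$ of $J$, so it is a multiple of $J$, and
the multiple is constant by equivariance. Since $\partial_A$ is a constant times the
gradient of $\xi_A$, integration by parts gives $\E[\partial_A\psi]=c\,\E[\xi_A\psi]$ with
$c$ independent of $A$ and $\psi$. For $A=E_{12}$ and $\psi=\xi_A$, both expectations equal
$(N-2)/(N-1)$. Thus $c=1$.
\end{proof}

\begin{lemma}\label{Kbounds}
Fix $k\ge0$. For all large $N$, and uniformly in unit vectors $A,B\in\so(N)$,
\begin{enumerate}
\item[(i)] $|\partial_A^kK(A,B)|\le C_k$;
\item[(ii)] $\|K(A,B)-\langle A,B\rangle\|_{L^2}\le CN^{-1/2}$;
\item[(iii)] $\E\,K(A,A)^{-k}\le C_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
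After conjugation we may assume
\begin{equation}\label{normal}
  A=\sum_{i=1}^{N/2}a_iE_i,\qquad E_i:=E_{2i-1,2i},\qquad a_i\ge0,\qquad\sum_ia_i^2=1.
\end{equation}

(i) The function in question is a combination of boundedly many traces of words in
$A,B,J$, with bounded coefficients. Each word has at least two letters from $\{A,B\}$.
These have Hilbert--Schmidt norm $\sqrt2$, and all letters have operator norm at most $1$.
So each trace has modulus at most $2$.

(ii) We have $\langle JAJ,B\rangle=-\sum_ia_i(Je_{2i-1})^TB(Je_{2i})$. Insert
\eqref{columns} in the term $i=1$. Each of $J_{12}^2B_{12}$, $J_{12}\,e_2^TBy'$,
$J_{12}\,y^TBe_1$ and $y^TBy'$ has $L^2$ norm $O(1/N)$. The same holds for every $i$, and
$\sum_ia_i\le\sqrt N$.

(iii) By \eqref{Kdef},
\[
  K(A,A)=\tfrac12|AJ-JA|^2\ge\tfrac14\sum_{a_i>0}a_i^2Y_i,\qquad
  Y_i=|Je_{2i}+a_i^{-1}AJe_{2i-1}|^2 .
\]
Given $Je_{2i-1}$, the vector $Je_{2i}$ is uniform on a sphere of dimension $N-4$ and
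radius $(1-J_{2i-1,2i}^2)^{1/2}$. A ball of radius $s<1$ covers at most a fraction $s^d$ of
the unit sphere $S^d$. Hence $\E Y_i^{-k}\le C_k\,\E(1-J_{12}^2)^{-k}\le C_k'$. By Jensen's
inequality, $K(A,A)^{-k}\le4^k\sum_{a_i>0} a_i^2Y_i^{-k}$.
\end{proof}

These bounds turn the loop equation into a local limit theorem with weights. Let
$B_1,\ldots,B_r$ be orthonormal, put $\xi=(\xi_{B_1},\ldots,\xi_{B_r})$, and let $Q$ be a
polynomial in $r$ variables. For $\omega\in\R^r\setminus\{0\}$ define
\begin{equation}\label{Gdef}
  G_Q(\omega)=\E[Q(\xi)\,\delta(\omega\cdot\xi)]
  :=\frac1{2\pi}\int_\R\E\bigl[Q(\xi)e^{it\omega\cdot\xi}\bigr]\,dt .
\end{equation}

\begin{lemma}\label{LCLT}
Fix $r$ and $Q$. For large $N$ the integral \eqref{Gdef} converges absolutely. As
$N\to\infty$, $G_Q$ converges in $C^2$ on $\{\frac12\le|\omega|\le1\}$ to the same
expression with $\xi$ a standard Gaussian vector. The convergence is uniform in the choice
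of $B_1,\ldots,B_r$.
\end{lemma}

\begin{proof}
Let $A$ be a unit vector and write $K=K(A,A)\le2$. Taking $\psi=\xi_A^{2k-1}$ in
\eqref{LE} bounds every moment of $\xi_A$ uniformly. Taking $\psi=e^{it\xi_A}$ and using
Lemma \ref{Kbounds}(ii) shows that $\varphi(t)=\E e^{it\xi_A}$ satisfies
$\varphi'=-t\varphi+O(|t|N^{-1/2})$. Hence $\xi$ converges in law to a standard Gaussian
vector, for any sequence of choices of the $B_l$. By the moment bounds the integrand of
\eqref{Gdef} and its $\omega$-derivatives converge for each $t$, uniformly in $\omega$.

To dominate them, use $\partial_Ae^{it\xi_A}=itKe^{it\xi_A}$ and \eqref{LE} to write
\[
  \E[\psi e^{it\xi_A}]=\frac1{it}\,\E\Bigl[\Bigl(\xi_A\frac\psi K-\partial_A\frac\psi K\Bigr)
  e^{it\xi_A}\Bigr].
\]
This is justified by replacing $1/K$ with $1/(K+\epsilon)$ and using Lemma
\ref{Kbounds}(iii). Start with $\psi$ a polynomial in $\xi$ and iterate $k$ times. The
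resulting weight is a fixed polynomial in $\xi$, $\xi_A$, $1/K$ and the bounded functions
of Lemma \ref{Kbounds}(i). Thus $|\E[\psi e^{it\xi_A}]|\le C(1+|t|)^{-k}$ for large $N$,
with $C$ depending only on $k$ and the polynomial. We apply this with
$A=\sum_l\omega_lB_l/|\omega|$. Each $\omega$-derivative brings down one factor $t\xi_{B_l}$,
so $k=4$ suffices.
\end{proof}

\section{Large $N$ solution of the extremal problem for $\Phi$}\label{LargeN}

To leading order $\Phi$ is constant on the unit sphere of $\so(N)$. The loop equation
expresses the next order of its gradient through the leading order of a quadratic
statistic, and the latter is given by Lemma \ref{LCLT}.

\begin{proposition}\label{Khin}
For all sufficiently large even $N$ and every unit vector $A\in\so(N)$,
\[
  \Phi(A)\le\frac1{\pi p_N},
\]
with equality if and only if $A$ has rank two.
\end{proposition}

\begin{proof}
For $a\in\R^{N/2}\setminus\{0\}$ put $M(a)=\E|\xi_A|$, where $A=\sum_ia_iE_i$. This is a
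$C^1$ function. We compute its gradient at a point satisfying \eqref{normal}. For $i\ne j$
let $Q_{ij}$ be $N-2$ times the Pfaffian of the principal submatrix of $J$ on the indices
$2i-1,2i,2j-1,2j$. For example
\[
  Q_{12}=\xi_{E_{12}}\xi_{E_{34}}-\xi_{E_{13}}\xi_{E_{24}}+\xi_{E_{14}}\xi_{E_{23}} .
\]
By \eqref{Kvalues},
\[
  K(E_i,A)=a_i+\frac1{N-2}\Bigl(-\xi_{E_i}\xi_A+\sum_{j\ne i}a_jQ_{ij}\Bigr).
\]
Apply \eqref{LE}, with $E_i$ in place of $A$, to a Gaussian mollification of the sign
function evaluated at $\xi_A$. Lemma \ref{LCLT} allows us to remove the mollification. The
term containing the factor $\xi_A$ disappears in the limit, and we get
\begin{equation}\label{grad}
  \frac{\partial M}{\partial a_i}=\E[\xi_{E_i}\sgn\xi_A]
  =2a_i\,\E[\delta(\xi_A)]+\frac2{N-2}\sum_{j\ne i}a_j\,\E[Q_{ij}\,\delta(\xi_A)] .
\end{equation}

We claim that, uniformly in $a$, $i$ and $j$,
\begin{equation}\label{Pf}
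  \E[Q_{ij}\,\delta(\xi_A)]=-\frac{a_ia_j}{\sqrt{2\pi}}\,(1+o(1)).
\end{equation}
Write $A=\omega_1E_i+\omega_2E_j+\omega_3Z$, with $Z$ a unit combination of the other
$E_l$, and regard the left side as a function $G(\omega)$ on $\R^3\setminus\{0\}$. Its
Gaussian analogue is $G_\infty(\omega)=-\omega_1\omega_2|\omega|^{-3}/\sqrt{2\pi}$. By
Lemma \ref{LCLT}, $G-G_\infty$ is $o(1)$ in $C^2$ on $\frac12\le|\omega|\le1$. Conjugation
by the reflection in $e_{2i}$ changes the signs of $\xi_{E_i}$ and $Q_{ij}$, and fixes
$\xi_{E_j}$ and $\xi_Z$. So $G-G_\infty$ is odd in $\omega_1$, and likewise in $\omega_2$.
Now let $|\omega|=1$. If $\omega_1\ge\frac12$, integrate the $\omega_2$-derivative from
$\omega_2=0$, and argue symmetrically if $\omega_2\ge\frac12$. Otherwise
$|\omega_3|\ge\frac12$, and we integrate the mixed derivative over
$[0,\omega_1]\times[0,\omega_2]$. In each case $|G-G_\infty|\le o(1)\,\omega_1\omega_2$,
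which is \eqref{Pf}.

Put $\gamma=1/(\sqrt{2\pi}\,(N-2))$. From \eqref{grad} and \eqref{Pf},
\[
  \frac{\partial M}{\partial a_i}
  =2a_i\Bigl(\E[\delta(\xi_A)]-\gamma\bigl(1-a_i^2+o(1)\bigr)\Bigr).
\]
Suppose that $a_1$ is the largest coordinate and $s_0:=a_1^2<1$. Join $a$ to
$(1,0,\ldots,0)$ by the path $a(s)=(\sqrt s,\sqrt{1-s}\;b)$, $s_0\le s\le1$, where $b$ is a
fixed unit vector. The term $\E[\delta(\xi_A)]$ cancels, leaving
\[
  \frac d{ds}M(a(s))=\gamma\Bigl(s-\sum_jb_j^2\,(1-s)b_j^2+o(1)\Bigr).
\]
Since $(1-s)b_j^2\le\min(s,1-s)$, the bracket is at least $(2s-1)_+-o(1)$. The function
$(2s-1)_+$ is nondecreasing and has mean $\frac14$ on $[0,1]$. Therefore
\[
  M(1,0,\ldots,0)-M(a)\ge\gamma\,(1-s_0)\bigl(\tfrac14-o(1)\bigr)>0
\]
for large $N$. Together with \eqref{PhiE} this proves the proposition.
\end{proof}

\section{Crofton's inequality with a remainder on the two-sphere}\label{Sphere}

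For $g:S^2\to\{\pm1\}$ let $Rg(q)$ be the mean of $g$ over the great circle $q^\perp$. The
operator $R$ is self-adjoint on $L^2(\sigma)$ and annihilates odd functions. Let $g_k$ be
the component of $g$ in the spherical harmonics of degree $k$, and define
\begin{equation}\label{Ddef}
  D(g)=\ell(g)-1+\langle g,Rg\rangle .
\end{equation}
We shall use the classical isoperimetric inequality on $S^2$, which says that
$\ell(g)^2\ge4v(1-v)$ when $v=\sigma(g=1)$.

\begin{lemma}\label{Dzero}
We have $D(g)\ge0$. If $D(g)=0$ then $g$ is constant or $\{g=1\}$ is a hemisphere.
\end{lemma}

\begin{proof}
By Crofton's formula, the expected number of jumps of $g$ on a random geodesic arc of
length $\pi/2$ is $\frac12\ell(g)$. The values at the two ends differ with probability
$\frac12(1-\langle g,Rg\rangle)$. So $D(g)\ge0$, and equality forces the jumps on almost
every great circle to be at least $\pi/2$ apart.

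In that case let $B$ be a disc of diameter less than $\pi/2$. Almost every great circle
meets each of $B\cap\{g=\pm1\}$ in an interval, up to a null set. By Fubini's theorem the
density points of each of these two sets form a convex set. Hence $g$ is constant on $B$,
or jumps across a single geodesic. So the boundary of $\{g=1\}$ is a disjoint union of
great circles, and there can be at most one.
\end{proof}

\begin{proposition}\label{Remainder}
There is an absolute constant $\kappa>0$ such that $D(g)\ge\kappa\|g_2\|^2$ for every
measurable $g:S^2\to\{\pm1\}$.
\end{proposition}

\begin{proof}
By approximation it suffices to consider sets with smooth boundary. If the statement
fails, there is a sequence of such functions $g$ whose $k$th member satisfies
\begin{equation}\label{contra}
  D(g)<\|g_2\|^2/k .
\end{equation}
We suppress the index and pass to subsequences freely. Since $\ell(g)\le3$, the sequence
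converges in $L^1$. By lower semicontinuity the limit has $D=0$, so Lemma \ref{Dzero}
applies to it.

Suppose the limit is constant, and let $v\to0$ be the measure of the smaller phase. Then
$D(g)\ge2\sqrt{v(1-v)}-4v$, while $\|g_2\|^2\le4v$. This contradicts \eqref{contra}. So in
suitable coordinates the limit is $\sgn z$, and $\ell(g)\to1$.

\smallskip\noindent\emph{Reduction to one curve.}
Let the boundary curves have lengths $2\pi\ell_i$. The smaller of the two discs bounded by
the $i$th curve has measure at most $\ell_i^2/2$, and $g$ is constant outside the union of
these discs. Hence
\[
  1-o(1)\le\sum_i\ell_i^2\le\ell(g)\max_i\ell_i .
\]
So one curve has $\ell_i\to1$, and the sum $\eta$ of the other $\ell_i$ tends to $0$.
Erasing the other curves changes $g$ on a set of measure at most $\eta^2/2$. This lowers
$D(g)$ by $\eta-O(\eta^2)$ and changes $\|g_2\|^2$ by $O(\eta^2)$. Thus \eqref{contra} is
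preserved, and we may assume that the boundary is a single curve.

\smallskip\noindent\emph{The length.}
After rotations tending to the identity, $g_1$ is a multiple of $z$. Parametrise the curve
by $t\in\R/2\pi\mathbb Z$ with constant speed $\ell=\ell(g)$. The curves converge uniformly
to a closed $1$-Lipschitz curve whose image contains the equator. This must be the equator
traversed once at unit speed. So we may assume that the longitude $s(t)$ and the latitude
$\phi(t)$ satisfy $s(t)\to t$ and $\phi(t)\to0$ uniformly.

Write $\dot s\cos\phi=\ell\cos\alpha$ and $\dot\phi=\ell\sin\alpha$, and let $[\,\cdot\,]$
denote the mean over a period. As $[\dot s]=1$ and $\cos\alpha\le1-\frac12\sin^2\alpha$,
\[
  \frac1\ell=\Bigl[\frac{\cos\alpha}{\cos\phi}\Bigr]
  \le1-\frac{[\dot\phi^2]}{2\ell^2}+\frac{1+o(1)}2\,[\phi^2].
\]
Put $\epsilon^2=[\dot\phi^2+\phi^2]$. Then $\epsilon>0$ because $g_2\ne0$. The last
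inequality shows that $\epsilon\to0$ and
\begin{equation}\label{length}
  \ell-1\ge\tfrac12\epsilon^2-[\phi^2]-o(\epsilon^2).
\end{equation}
The functions $\phi/\epsilon$ converge uniformly, and weakly in $H^1$, to a function $u$.
Its Fourier coefficients satisfy
\begin{equation}\label{H1}
  \sum_j(1+j^2)|\hat u_j|^2\le1 .
\end{equation}

\smallskip\noindent\emph{The quadratic terms.}
The curve lies in a band $|\phi-\epsilon u(s)|\le o(\epsilon)$, with $g=1$ above the band
and $g=-1$ below it. Put $h=g-\sgn z$, which is supported where $|\phi|=O(\epsilon)$. Since
$d\sigma=\cos\phi\,d\phi\,ds/4\pi$, the measures $\epsilon^{-1}h\,d\sigma$ have bounded
variation and converge weakly to $-u(s)\,ds/2\pi$ on the equator. Hence
$\|g_2\|=\|h_2\|=O(\epsilon)$, and our normalisation of $g_1$ gives $\hat u_{\pm1}=0$.

Let $q$ be a point of the support of $h$ with longitude $s$. The circle $q^\perp$ crosses
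the equator at the longitudes $s\pm\pi/2$, at an angle $\pi/2+O(\epsilon)$. So, uniformly
in $q$,
\[
  Rh(q)=-\frac\epsilon\pi\bigl(u(s+\tfrac\pi2)+u(s-\tfrac\pi2)\bigr)+o(\epsilon).
\]
As $\sgn z$ is odd, it follows that
\[
  \langle g,Rg\rangle=\langle h,Rh\rangle
  =\frac{2\epsilon^2}\pi\sum_j|\hat u_j|^2\cos\frac{j\pi}2+o(\epsilon^2).
\]
With \eqref{length} this gives
\[
  \liminf\frac{D(g)}{\epsilon^2}\ge\frac12-\sum_j|\hat u_j|^2
  \Bigl(1-\frac2\pi\cos\frac{j\pi}2\Bigr).
\]
For $j\ne\pm1$ the last bracket is at most $(1-\frac2\pi)(1+j^2)$, because
$1+\frac2\pi<5(1-\frac2\pi)$. By \eqref{H1} the right side is at least
$\frac2\pi-\frac12>0$. But \eqref{contra} gives $D(g)=o(\epsilon^2)$, a contradiction.
\end{proof}

\section{Characters of $\SO(4n)$ at a complex structure}\label{Char}

Let $V_k$ be the irreducible representation of $\Sp(1)$ of dimension $k+1$. For a complex
representation $\rho$ of $\SO(4n)$ with character $\chi_\rho$, let $m_k(\rho)$ be the
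multiplicity of $V_k$ in the restriction of $\rho$ to $H$.

\begin{proposition}\label{CharBound}
If $n\ge24$ and $\rho$ is irreducible and nontrivial, then
\[
  |\chi_\rho(\mathbf i)|\le\frac{30}n\,m_2(\rho).
\]
\end{proposition}

\begin{proof}
We use the chain $H\subset\Sp(1)^n\subset\Sp(n)\subset\SO(4n)$, in which $H$ is the
diagonal subgroup of $\Sp(1)^n$. For $c\in\mathbb Z_{\ge0}^n$ put
$V_c=V_{c_1}\otimes\cdots\otimes V_{c_n}$ and $|c|=\sum_ic_i$. Let $M(c)$ be the
multiplicity of $V_c$ in $\rho$, and let $t(c)$ be the multiplicity of $V_2$ in $V_c|_H$.
The character of $V_k$ at $\mathbf i$ is $0$ for odd $k$ and $\pm1$ for even $k$. Call $c$
\emph{even} if all its entries are even. Then
\begin{equation}\label{twosums}
  |\chi_\rho(\mathbf i)|\le\sum_{c\text{ even}}M(c),\qquad
  m_2:=m_2(\rho)=\sum_cM(c)\,t(c).
\end{equation}

We need two classical facts.
\begin{enumerate}
\item[(a)] $V_c|_H$ contains $V_k$ whenever $k\equiv|c|\pmod2$ and
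$2\max_ic_i-|c|\le k\le|c|$.
\item[(b)] $M(c)$ does not decrease if $c_i,c_j$ are changed so that $c_i+c_j$ is preserved
and $|c_i-c_j|$ does not increase. In particular $M$ is symmetric.
\end{enumerate}
Fact (a) follows from the Clebsch--Gordan rule. For (b), first restrict $\rho$ to
$\Sp(2)\times\Sp(1)^{n-2}$. Then use the branching rule from $\mathrm{Spin}(5)=\Sp(2)$ to
$\mathrm{Spin}(4)=\Sp(1)^2$ \cite[\S8.1]{GW}. It says that the representation of highest
weight $(\lambda_1,\lambda_2)$ is the sum, without multiplicity, of the
$V_{c_i}\otimes V_{c_j}$ for which
\[
  \lambda_1\ge\tfrac12(c_i+c_j)\ge\lambda_2\ge\tfrac12|c_i-c_j|,
\]
with all differences integers.

We split the even $c$ into three classes. Put $L=\max_ic_i$, and call an entry \emph{large}
if it exceeds $L/2$.

\smallskip\noindent\emph{Class 1: $c=0$.}
Let $\mathfrak g_j\subset\so(4n)$ be the off-diagonal block joining the first and the $j$th
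copies of $\mathbb H$. Its complexification is four copies of $V_1\otimes V_1$ under the
corresponding two factors of $\Sp(1)^n$. A vector $\psi$ fixed by $\Sp(1)^n$ defines
equivariant maps $X\mapsto\rho(X)\psi$ on $\mathfrak g_2,\ldots,\mathfrak g_n$. These
blocks generate $\so(4n)$, and $\rho$ has no invariant vector. So the maps all vanish only
if $\psi=0$. With $M_1=M(1,1,0,\ldots,0)$ we get $M(0)\le4(n-1)M_1$. On the other hand
$m_2\ge\binom n2M_1$. Thus $M(0)\le8m_2/n$.

\smallskip\noindent\emph{Class 2: $c\ne0$, with more than $n/2$ large entries.}
We can form at least $n/6-2\ge n/12$ disjoint triples of large entries while leaving three
large entries unused. By (a), the tensor product over each triple contains $V_0\oplus V_2$,
and the tensor product over all the remaining entries contains $V_0$. Hence $t(c)\ge n/12$.
This class contributes at most $12m_2/n$ to the first sum in \eqref{twosums}.

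\smallskip\noindent\emph{Class 3: $c\ne0$, with at most $n/2$ large entries.}
Let $i$ be the first index with $c_i=L$, and let $l\ne i$ be the first index of a largest
remaining entry. There are at least $n/2-1$ indices $j\ne i,l$ with $c_j\le L/2$. Let $r$
be the odd member of $\{L/2,L/2-1\}$. For each such $j$ define $c'$ by
\[
  c_i'=L-r,\qquad c_j'=c_j+r,
\]
with the other entries unchanged. Since $0<r\le L-c_j$, fact (b) gives $M(c')\ge M(c)$.
Moreover $c_i'\le c_j'+2$ and $c_j'\le c_l'+c_i'$, and every other entry is at most
$L\le c_i'+c_j'$. So $t(c')\ge1$ by (a).

The vector $c'$ has exactly two odd entries, and $c_i'\in\{L/2,L/2+1\}$. Hence it arises
from at most four pairs $(c,j)$. This class therefore contributes at most
$4m_2/(n/2-1)\le9m_2/n$.

\smallskip
Adding the three contributions completes the proof.
\end{proof}

\section{The isoperimetric regions}\label{Proofs}

From now on $N=4n$, where $n\ge\max(24,23/\kappa)$ and $n$ is so large that Proposition
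\ref{Khin} holds.

\subsection{The inequality}\label{Ineq}
Let $\Omega$ have finite perimeter and measure $v$. Put $f=2\cdot1_\Omega-1$, and let
$g=f\circ\iota$ be its restriction to a random slice. Decompose $f=\sum_\rho f_\rho$ into
isotypic components for right translation.

If $q,q'\in S^2$ are at an angle $\theta$, then $q^{-1}q'$ is conjugate in $H$ to
$e^{\theta\mathbf i}$. Averaging over $O$ and using Schur's lemma, we find
\begin{equation}\label{corr}
  \E[g(q)g(q')]=\sum_\rho\|f_\rho\|^2\,
  \frac{\chi_\rho(e^{\theta\mathbf i})+\chi_{\rho'}(e^{\theta\mathbf i})}{2\dim\rho}
  =\sum_{k\ge0}w_k\,\frac{\sin(k+1)\theta}{(k+1)\sin\theta}.
\end{equation}
Here $\rho'$ is $\rho$ twisted by conjugation with a reflection, and
\[
  w_k=(k+1)\sum_\rho\|f_\rho\|^2\,\frac{m_k(\rho)+m_k(\rho')}{2\dim\rho}\ge0,\qquad
  \sum_kw_k=1 .
\]
Put $\theta=\pi/2$ in \eqref{corr}. The trivial representation contributes $(2v-1)^2$, and
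Proposition \ref{CharBound} bounds the other terms. Thus
\begin{equation}\label{loss}
  \E\langle g,Rg\rangle\le(2v-1)^2+\frac{10}n\,w_2 .
\end{equation}

Next, $\E\|g_2\|^2$ is the coefficient of the Legendre polynomial $P_2(\cos\theta)$ in
\eqref{corr}. Each kernel on the right of \eqref{corr} is positive definite on $S^3$, hence
on $S^2$, so its Legendre coefficients are nonnegative. The kernel with $k=2$ is
$\frac89P_2(\cos\theta)+\frac19$. By Proposition \ref{Remainder},
\begin{equation}\label{gain}
  \E D(g)\ge\frac{8\kappa}9\,w_2\ge\frac{20}n\,w_2 .
\end{equation}
Now combine Proposition \ref{Khin}, Lemma \ref{Slice}, \eqref{Ddef}, \eqref{loss} and
\eqref{gain}:
\begin{equation}\label{chain}
  \frac{\Per(\Omega)}{p_N}\ \ge\ \pi\int\Phi(\nu)\,dP\ \ge\ \E\,\ell(g)
  \ \ge\ 4v(1-v)+\tfrac12\E D(g).
\end{equation}
This proves \eqref{main}. The caps $C(x,y,0)$ give equality, and the value of the Cheeger
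constant follows.

\subsection{The case of equality}\label{Equal}
Let $v=\frac12$ and $\Per(\Omega)=p_N$, so that $\Omega$ is an isoperimetric region. Let
$\partial\Omega$ be the set of points all of whose neighbourhoods meet both $\Omega$ and
its complement in positive measure. By the regularity theorem \cite{Mor}, $\partial\Omega$
is the disjoint union of a real analytic hypersurface $\Sigma$ and a closed singular set of
codimension at least $8$ in the group.

Equality holds throughout \eqref{chain}. By Proposition \ref{Khin}, $\nu$ has rank two
everywhere on $\Sigma$. Also $D(g)=0$ almost surely and $\E\,\ell(g)=1$. By Lemma
\ref{Dzero} almost every slice is then a hemisphere. So for almost every $(U,J)$ the circle
$Ue^{tJ}$ meets $\Omega$ in a half circle.

\smallskip\noindent\emph{Step 1: if $U\in\Sigma$, $J\in\mathcal J$ and $J\perp\nu(U)$, then
$Ue^{tJ}\in\Sigma$ for small $t$.}
Suppose first that $\langle\nu(U),J'\rangle>0$. All circles close to $Ue^{tJ'}$ enter
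$\Omega$ near $t=0$, and almost all of them stay there for a time $\pi$. So for $0<t<\pi$
the point $Ue^{tJ'}$ lies in the support of $1_\Omega\mu$. If
$\langle\nu(U),J'\rangle<0$ the same holds with the complement of $\Omega$. By
\eqref{Kvalues} the function $\langle\nu(U),\cdot\rangle$ has nonzero gradient at $J$, so
$J$ is a limit of complex structures of both kinds. Hence $Ue^{tJ}\in\partial\Omega$ for
$0<t<\pi$. The same applies to $-J$, and $\Sigma$ is open in $\partial\Omega$.

\smallskip\noindent\emph{Step 2: the derivative of the normal.}
Fix $U\in\Sigma$, and let $\Pi$ be the range of $\nu=\nu(U)$, a plane. Write
\[
  \so(N)=\R\nu\oplus\mathfrak p\oplus\mathfrak k,\qquad
  \mathfrak p=\Pi\wedge\Pi^\perp,\qquad\mathfrak k=\so(\Pi^\perp),
\]
and identify $\mathfrak p$ with the $2\times(N-2)$ matrices. The shape operator of $\Sigma$
is the symmetric map
\[
  SX=d\nu(X)+\tfrac12[X,\nu],\qquad X\in\mathfrak p\oplus\mathfrak k .
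\]
The normal stays in the adjoint orbit of $\nu$, whose tangent space is $\mathfrak p$. Hence
$S$ has range in $\mathfrak p$. By symmetry $S$ vanishes on $\mathfrak k$, and so does
$d\nu$. This holds at every point of $\Sigma$. For $X\in\mathfrak k$, consider the vector
field on $\Sigma$ whose value at each point is the projection of $X$ onto the space
$\mathfrak k$ at that point. The normal is constant along its integral curve through $U$,
so that curve is $Ue^{tX}$. Thus $Uk\in\Sigma$ and $\nu(Uk)=\nu$ for all
$k\in\SO(\Pi^\perp)$ near the identity.

As $J$ runs through the complex structures orthogonal to $\nu$, its component
$Y\in\mathfrak p$ runs through all matrices with orthonormal rows $y,y'$. By Step 1,
$\langle SY,Y\rangle=\langle SJ,J\rangle=0$. Write this quadratic form as
$Q_1(y)+Q_2(y,y')+Q_3(y')$, with $Q_2$ bilinear. Changing the sign of $y'$ shows that $Q_2$
vanishes on orthogonal pairs, so it is a multiple of the inner product. Then
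$Q_1(y)=-Q_3(y')$ on orthonormal pairs, so $Q_1$ and $Q_3$ are constant on the unit sphere.
Hence $S$ acts on $\mathfrak p$ by left multiplication with a symmetric $2\times2$ matrix.
The map $[\,\cdot\,,\nu]$ acts by left multiplication with a rotation through a right
angle. Therefore
\[
  d\nu(Y)=\Lambda Y\qquad(Y\in\mathfrak p)
\]
for a nonzero $2\times2$ matrix $\Lambda$.

\smallskip\noindent\emph{Step 3: $\Lambda$ has rank one.}
Let $J\perp\nu$ and let $k$ be as above. Apply Step 1 at $Uk$ to $k^{-1}Jk$. It gives
$Ue^{tJ}k\in\Sigma$, so $\nu(Ue^{tJ})$ is orthogonal to the fixed space $\mathfrak k$ for
small $t$. Write this normal as $b(t)\wedge b'(t)$ with $b,b'$ smooth and orthonormal. Its
component in $\mathfrak k$ is the wedge product of the components of $b$ and $b'$ in
$\Pi^\perp$. The vanishing of the term of order $t^2$ says that the two rows of
$d\nu(J)=\Lambda Y$ are linearly dependent. As $Y$ has rank two, $\Lambda$ has rank one.

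\smallskip\noindent\emph{Step 4: conclusion.}
Locally on $\Sigma$, choose smooth orthonormal vectors $y,z$ with $\nu=y\wedge z$ and with
$y$ spanning the range of $\Lambda$. Then $d\nu$ has range $y\wedge\Pi^\perp$. This means
that $dy=\alpha z$ for a one-form $\alpha$, and that the component $(dz)^\perp$ of $dz$ in
$\Pi^\perp$ has rank $N-2$. Differentiating the first relation gives
$\alpha\wedge(dz)^\perp=0$. Hence $\alpha=0$, and $y$ is locally constant.

It follows that $\so(y^\perp)$ is tangent to $\Sigma$ near $U$. So $\Sigma$ is locally the
preimage of a hypersurface of $S^{N-1}$ under $V\mapsto Vy$. By Step 1 this hypersurface
contains an arc of a great circle in every tangent direction, so it is totally geodesic.
Thus an open piece of $\Sigma$ lies in $\Sigma_0=\partial C(x,y,0)$ for some $x$. Removing
the singular set does not disconnect $\Sigma_0$, so analytic continuation gives
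$\Sigma_0\subset\partial\Omega$. Since $\Sigma_0$ accounts for the whole perimeter $p_N$,
we conclude that $\Omega=C(\pm x,y,0)$. This completes the proof of Theorem \ref{Main}.
\qed

\subsection{Volumes near one half}\label{NearHalf}
Isoperimetric regions exist in every volume, and caps of equal measure are congruent. So to
prove Theorem \ref{Near} it suffices to show that any sequence of isoperimetric regions
$\Omega_k$ with $\mu(\Omega_k)\to\frac12$ contains a cap.

Comparison with caps gives $\limsup\Per(\Omega_k)\le p_N$. By compactness and Theorem
\ref{Main}, we may assume that $\Omega_k\to\{U_{11}>0\}$ in $L^1$. We use the following
standard consequence of Allard's theorem (see \cite{MR}). If isoperimetric regions converge
in $L^1$ to one with nonempty smooth boundary $\Sigma_0$, then their boundaries are
eventually normal graphs over $\Sigma_0$, of constant mean curvature, tending to $\Sigma_0$
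in $C^{2,\alpha}$. Here $\Sigma_0=\{U_{11}=0\}$.

The fibres of $U\mapsto Ue_1$ are totally geodesic. So the parallel hypersurfaces
$\{U_{11}=\sin r\}$ have the mean curvature of the corresponding spheres in $S^{N-1}$,
which is $(N-2)\tan r$ up to sign. Hence the Jacobi operator of $\Sigma_0$ is
$\Delta+N-2$.

To find its kernel, regard $\Sigma_0$ as the oriented frame bundle of $S^{N-1}$ restricted
to the equator $S^{N-2}$. Then $-\Delta$ is the sum of the Casimir operator of $\SO(N-1)$
and the horizontal Laplacian. These commute and are nonnegative. Functions that are
constant on the fibres contribute the first harmonics of $S^{N-2}$, a space of dimension
$N-1$. On the nontrivial irreducible representations the Casimir eigenvalue is at least
$N-2$, with equality only for the vector representation. The remaining Jacobi fields
therefore correspond, $N-1$ at a time, to parallel sections of
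$TS^{N-1}|_{S^{N-2}}=TS^{N-2}\oplus\R$. These sections form a line. So the kernel has
dimension $2N-2$.

Let $\mathcal H(\psi)$ be the mean curvature of the normal graph of $\psi$, and let
$\mathsf P$ be the projection onto the orthogonal complement of the kernel. The map
$(\psi,h)\mapsto\mathsf P(\mathcal H(\psi)-h)$ on $C^{2,\alpha}\times\R$ is a submersion at
the origin. Its zero set is locally a manifold of dimension $2N-1$, and it contains all
nearby graphs of constant mean curvature. The caps $C(x,y,t)$ near $C(e_1,e_1,0)$ form a
family in this manifold with $2N-1$ parameters. Their normal variations $U_{j1}$, $U_{1j}$
$(j\ge2)$ and $1$ are linearly independent, so they fill a neighbourhood of the origin.
Hence $\Omega_k$ is a cap for large $k$. \qed

\begin{remark}
By the coarea formula, \eqref{main} is equivalent to the sharp $L^1$ Poincar\'e inequality
\[
  \iint|u(U)-u(V)|\,d\mu(U)\,d\mu(V)\le\frac1{2p_N}\int|\nabla u|\,d\mu .
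\]
Pulling sets back to the group also shows that each Stiefel manifold $\SO(N)/\SO(N-k)$,
$1\le k<N$, with the quotient metric, has Cheeger constant $2p_N$ for the same values
of $N$.
\end{remark}

\begin{remark}
Divisibility by four is used only to form the slices. For every large even $N$,
Proposition \ref{Khin} already gives $\Per(\Omega)\ge p_N$ when $-\Omega$ is the complement
of $\Omega$, because almost every circle $Ue^{tJ}$ then crosses the boundary at least
twice.
\end{remark}

\section{A short survey of related work}\label{Survey}

Lower bounds for isoperimetry on the classical groups go back to Gromov and Milman
\cite{GM}, who used Ricci curvature. The Gaussian form of the curvature bound quoted in the
Introduction is due to Bakry and Ledoux \cite{BL}. The closest result to ours in high
dimension is the limit theorem of \cite{CSUY}. It covers all the classical families and is
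proved by comparing Haar and Gaussian moments. It is asymptotic, whereas Theorems
\ref{Main} and \ref{Near} give the exact constant and the minimisers. The exact solution
for $\SO(3)$ is due to Ritor\'e and Ros \cite{RR}. There the half-volume minimiser is
bounded by a Clifford torus, which is the surface $\{U_{11}=0\}$. Viana \cite{Via} extended
their theorem to all real projective spaces. Both works classify stable hypersurfaces of
constant mean curvature, which we have not needed to do.

Integrating a gradient along a random quarter circle is the argument of Maurey and Pisier
in Gaussian space \cite{Pis}. Kindler and O'Donnell \cite{KO} used such rotations to prove
the Gaussian isoperimetric inequality at volume $\frac12$. In that setting the two ends of
the arc are independent and its direction is isotropic. Both properties fail on $\SO(N)$.
Sections \ref{Sphere} and \ref{Char} deal with the first failure, and \S\ref{LargeN} with
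the second. Proving that a cycle in a homogeneous space minimises volume by maximising the
density in a Crofton formula is a known method; see L\^e \cite{Le}. The last step of
Proposition \ref{Remainder} is a perturbation argument of the type introduced by Fuglede
\cite{Fug}.

Integration by parts identities which determine each order in $1/N$ from lower orders of
other correlators are the loop equations of random matrix theory. See \cite{Gui} for a
general account and \cite{WF} for circular ensembles. Our proof needs one step of such a
hierarchy, namely \eqref{grad}. The Gaussian limit in Lemma \ref{LCLT} is obtained as in
Stein's method for linear functions of Haar matrices \cite{Mec}, and the decay of the
characteristic function by the integration by parts of Malliavin calculus \cite{Nua}.

\end{document}
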